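\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\RP}{{\mathbb R}P}
\newcommand{\pf}{\noindent{\bf Proof.}\quad}
\newcommand{\epf}{\hfill$\Box$\vspace{2mm}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Inscribing orthonormal bases and tight frames\\ in symplectically rigid sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kakutani--Yamabe--Yujob\^o theorem is extended from one function
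to any number of Poisson commuting functions on $\CP^{n-1}$. Every
heavy set is shown to contain an orthonormal basis, and the largest
Gromov widths of open sets without an orthogonal pair and without an
orthonormal basis are determined.
\end{abstract}

\tableofcontents

\section{Introduction}

A recurring question in geometry is the following {\bf Inscription
Problem}: given a finite configuration of points and a class of
subsets, such as the level sets of a map, decide whether a congruent
copy of the configuration lies in one of these subsets.

{\bf The classical result} is due to Kakutani \cite{Ka} for $n=3$ and
to Yamabe--Yujob\^o \cite{YY} for all $n$: a continuous real function
on the unit sphere of $\R^n$ is constant on some orthonormal basis.
By restriction to real vectors the same holds for one function on
$\CP^{n-1}$. Knaster \cite{Kn} asked for extensions to other
configurations and to several functions, and these fail in general
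(see \cite{KS}). In fact there are three quadratic functions on
$\CP^{n-1}$ which are simultaneously constant on no orthonormal basis
(Proposition~\ref{prop:opt}). We shall show that a symplectic
hypothesis removes every restriction on the number of functions. More
generally we solve the inscription problem for orthonormal bases, in
all dimensions, in the following four situations.

\begin{description}
\item[I.] The subsets are the {\bf common level sets of Poisson
commuting functions} on $\CP^{n-1}$. No independence or regularity of
the level sets is assumed.

\item[II.] The subset is {\bf heavy} in the sense of
Entov--Polterovich (Definition~\ref{def:heavy}).

\item[III.] The subset is a {\bf monotone Lagrangian submanifold}
with nonzero Floer homology over $\Z_2$, for example a Hamiltonian
deformation of the Clifford torus or of $\RP^{n-1}$.

\item[IV.] The subset is a {\bf symplectically embedded ball}. For
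pairs of points this is the symplectic form of Witsenhausen's problem
\cite{Wi} on sets without orthogonal pairs, with Gromov width in
place of measure.
\end{description}

For $n=2$ these are statements about antipodal points and areas on
the two-sphere. For $n\ge3$ we know of no earlier treatment, beyond
the case of one function in I, and we have not seen the questions
stated in print. The closest works give a different kind of
conclusion. Entov--Polterovich \cite{EP2} proved that commuting
functions have a non-displaceable common level set.
Dickstein--Ganor--Polterovich--Zapolsky \cite{DGPZ} refined this, and
by Mak--Sun--Varolgunes \cite{MSV} the level set can be taken heavy.
Our results say what such a set must contain metrically. The use of
Lagrangian submanifolds for inscription problems in the plane is due
to Greene--Lobb \cite{GL}.

In Section~\ref{sec:2} we prove a trace formula for the spectral
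invariants $c_0,\dots,c_{n-1}$ of $\CP^{n-1}$: {\bf for any
continuous functions $H_1,\dots,H_n$ there is an orthonormal basis
$e_1,\dots,e_n$ with}
$$
H_1(e_1)+\cdots+H_n(e_n)=c_0(H_1)+\cdots+c_{n-1}(H_n).
$$
It comes from an Euler number on the manifold of orthonormal bases,
which is a Lagrangian submanifold of $(\CP^{n-1})^n$. This embedding
appears in Bykov's work \cite{By} on spin chains. The Floer theory we
apply to it is that of Biran--Cornea \cite{BC} and Leclercq--Zapolsky
\cite{LZ}.

Section~\ref{sec:3} treats I, II and III. {\bf Any family of Poisson
commuting functions is constant on some orthonormal basis, and on some
tight frame of each length $N\ge n$} (Theorem~\ref{th:inv}). {\bf
Every heavy set contains an orthonormal basis}
(Theorem~\ref{th:heavy}). A Lagrangian submanifold as in III also
contains the $n+1$ vertices of a regular simplex, and no fixed
configuration of more than $n+1$ points lies in all such Lagrangians.

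In Section~\ref{sec:4} we turn to IV. {\bf An open set without
orthogonal pairs has Gromov width at most $1/2$, an open set without
orthonormal bases has Gromov width at most $1-1/n$, and both bounds
are attained} (Corollary~\ref{cor:width}). For $k$ mutually
orthogonal points with $2<k<n$ we obtain a bound independent of $n$,
but we do not determine the best one.

{\bf Throughout}, $n\ge2$, $m=n-1$, and $M=\CP^m$ carries the
Fubini--Study form $\omega$ for which lines have area $1$. Points of
$M$ are written as unit vectors of $\C^n$, taken up to phase. A {\bf
tight frame} of length $N$ is a tuple $(x_1,\dots,x_N)\in M^N$ with
$$
\sum_{i=1}^N x_ix_i^*=\frac Nn\,I .
$$
For $N=n$ this is an orthonormal basis.

{\bf How to read this paper}. Everything rests on
Theorem~\ref{th:trace}. The standard facts from Floer theory that we
use are listed in \S\ref{sec:2.1} and Appendix~\ref{app:A}. Three
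further published results are stated in Section~\ref{sec:3} at the
places where they are needed.

\section{The trace formula for spectral invariants}\label{sec:2}

We first fix notation and recall known results. Then we study the
Lagrangian submanifold of orthonormal bases and derive the formula.

\subsection{Spectral invariants and heavy sets}\label{sec:2.1}

Let $\F$ be $\Z_2$ or $\Q$. For a closed monotone symplectic manifold
$X$, a nonzero class $\alpha$ in its quantum homology $QH_*(X)$ over
$\F$, and a continuous Hamiltonian $H$, let $c(\alpha,H)$ be the
spectral invariant \cite{Oh,EP1,EP3}. Except in Appendix~\ref{app:A}
our Hamiltonians do not depend on time.

One has $QH_*(M)=\F[u,u^{-1}]$, where $u^j$ has degree $2m-2j$ and,
for $0\le j\le m$, is the class of a linear subspace of codimension
$j$. Put
$$
c_j(H)=c(u^j,H),\qquad j\in\Z .
$$
The following properties are standard.

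\begin{description}
\item[(S1)] $c_j(0)=0$ for $0\le j\le m$, and $c_{j+n}=c_j-1$.
Moreover $c_j(H+\kappa)=c_j(H)+\kappa$ for constants $\kappa$, and
$H\le K$ implies $c_j(H)\le c_j(K)$. In particular $c_j$ is
$1$-Lipschitz for the uniform norm.

\item[(S2)] $c_{i+j}(H+K)\le c_i(H)+c_j(K)$ if $H,K$ are smooth and
$\{H,K\}=0$. By approximation this also holds if $H,K$ are multiples
of one continuous function.

\item[(S3)] $c_j(H)=-c_{m-j}(-H)$. (This is Poincar\'e duality
\cite{EP1}, together with the fact that each graded piece of
$QH_*(M)$ has dimension at most one.)

\item[(S4)] $c_0(H)=\max H$ if $H$ is $C^2$-small.

\item[(S5)] If $X_1\times X_2$ is monotone and $(H_1\oplus
H_2)(x_1,x_2)=H_1(x_1)+H_2(x_2)$, then
$c(\alpha_1\otimes\alpha_2,H_1\oplus H_2)\le
c(\alpha_1,H_1)+c(\alpha_2,H_2)$; see \cite[\S5]{EP3}.
\end{description}

By (S1) and (S2) we have $c_0\ge c_1\ge\cdots\ge c_n=c_0-1$, and
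$k\mapsto c_0(kH)$ is subadditive. Hence the limit
\begin{equation}\label{e:zeta}
\zeta(H)=\lim_{k\to\infty}\frac{c_j(kH)}{k}
\end{equation}
exists and does not depend on $j$. It is the symplectic quasi-state
of \cite{EP2}. By (S3), $\zeta(-H)=-\zeta(H)$.

\begin{definition}\label{def:heavy}
{\rm (\cite{EP3}) A nonempty closed set $S\subset M$ is {\bf heavy}
(over $\F$) if $\zeta(H)\ge\min_SH$ for all continuous $H$.}
\end{definition}

Applying the definition to $-H$ as well, we see that a heavy set
satisfies
\begin{equation}\label{e:heavy}
\min_SH\le\zeta(H)\le\max_SH .
\end{equation}

Next let $L\subset X$ be a closed connected monotone Lagrangian
submanifold with minimal Maslov number $N_L\ge2$. If $\F=\Q$ we
assume that $L$ is spin. We need two facts on its quantum homology
$QH_*(L)$, which is isomorphic to its Floer homology.

\begin{description}
\item[(L1)] (\cite{BC}, and \cite{Za} for signs.) $QH_*(L)$ is the
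homology of the pearl complex. This is the free $\F[t,t^{-1}]$-module
on the critical points of a Morse function on $L$, with $\deg t=-N_L$
and a differential of degree $-1$. It is a ring with unit $[L]$ and a
unital module over $QH_*(X)$. On the chain level the action
$\alpha\bullet$ of a class $\alpha\in H_*(X;\F)$ involves only
nonnegative powers of $t$, and its $t^0$-part is the ordinary
intersection with $\alpha$.

\item[(L2)] (\cite{LZ}.) Let $A_L>0$ be the area of a disc class of
Maslov index $N_L$. For $0\ne\beta\in QH_*(L)$ let $\nu(\beta)$ be
the infimum, over cycles representing $\beta$, of $-A_L$ times the
lowest exponent of $t$ in the cycle. If $QH_*(L)\ne0$ then
$\nu([L])=0$. If $\alpha\bullet[L]\ne0$ then
\begin{equation}\label{e:control}
c(\alpha,H)\ge\nu(\alpha\bullet[L])+\min_LH .
\end{equation}
\end{description}

In terms of the Lagrangian spectral invariant $\ell$ of \cite{LZ},
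inequality (\ref{e:control}) combines the module property
$\ell(\alpha\bullet[L],H)\le c(\alpha,H)+\ell([L],0)$, the
normalization $\ell([L],0)=0$, and Lagrangian control
$\ell(\beta,H)\ge\nu(\beta)+\min_LH$. Taking $\alpha=[X]$ gives
\begin{equation}\label{e:unit}
c([X],H)\ge\min_LH\qquad\mbox{if }QH_*(L)\ne0 .
\end{equation}
In particular such an $L\subset M$ is heavy. Over $\Z_2$ this applies
to $\RP^m$, to the Clifford torus
$$
T^m=\{|z_1|^2=\cdots=|z_n|^2=1/n\},
$$
and to their images under Hamiltonian diffeomorphisms \cite{BC}.

\subsection{The strategy and an example}\label{sec:2.2}

An orthonormal basis with $e_i\in S_i$ is a point where
$S_1\times\cdots\times S_n$ meets
$$
{\cal O}=\{(e_1,\dots,e_n)\in M^n\,|\,e_i\perp e_j\mbox{ for }i\ne j\}.
$$
Homology alone cannot force such a point. Indeed every torus
$\{|z_i|^2=p_i\}$ with all $p_i>0$ is Lagrangian isotopic to $T^m$,
but by Parseval's identity it contains an orthonormal basis only if
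all $p_i=1/n$. So we use homology only when the $S_i$ are linear
subspaces, where the count is an Euler number equal to $\pm1$.
Inequality (\ref{e:control}) then carries this count over to
arbitrary functions.

\begin{example}\label{ex:trace}
{\rm Let $H(x)=\langle Ax,x\rangle$ for a small Hermitian matrix $A$.
For $C^2$-small functions the $c_j$ are the usual minimax values, so
$c_0(H)\ge\cdots\ge c_m(H)$ are the eigenvalues of $A$. With
$H_1=\cdots=H_n=H$ the formula of the Introduction becomes
$\sum_i\langle Ae_i,e_i\rangle={\rm tr}\,A$. This explains its name.
The applications use it for large multiples of a function, where the
$c_j$ are no longer topological quantities.}
\end{example}

\subsection{The Lagrangian submanifold of orthonormal bases}\label{sec:2.3}

Give $X=M^n$ the form $\omega\oplus\cdots\oplus\omega$.

\begin{lemma}\label{lem:flag}
${\cal O}$ is a closed, connected, spin, monotone Lagrangian
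submanifold of $X$ with minimal Maslov number $2n$.
\end{lemma}

\pf The group $SU(n)$ acts diagonally on $X$, with moment map
proportional to $\sum_i(x_ix_i^*-\frac1nI)$. The set ${\cal O}$ is one
orbit and lies in the zero level of this map, so it is isotropic. It
is the flag manifold $SU(n)/T$, $T$ a maximal torus. Its dimension
$n(n-1)$ is half of $\dim X$, so it is Lagrangian.

The flag manifold is simply connected. It is spin, since as a regular
adjoint orbit it has trivial normal bundle in a vector space. As
$\pi_1({\cal O})=0$, the map $\pi_2(X)\to\pi_2(X,{\cal O})$ is onto.
On a spherical class the Maslov index is twice the first Chern number,
which is $2n$ times the area. The areas of spherical classes form
$\Z$. This gives the remaining assertions. \epf

\begin{lemma}\label{lem:euler}
Let $\alpha=u^0\otimes u^1\otimes\cdots\otimes u^{n-1}\in H_*(X;\F)$.
Then $\alpha\bullet[{\cal O}]\ne0$ and $\nu(\alpha\bullet[{\cal
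O}])=0$.
\end{lemma}

\pf {\bf Step 1}. We compute the ordinary intersection. Let
$v_1,\dots,v_n$ be the standard basis and $V_i={\rm
span}(v_i,\dots,v_n)$. Then $\alpha$ is represented by
$Y=P(V_1)\times\cdots\times P(V_n)$, which has dimension $n(n-1)$. If
$(e_1,\dots,e_n)\in Y\cap{\cal O}$, then $e_n=v_n$, hence
$e_{n-1}=v_{n-1}$, and so on. Thus $Y\cap{\cal O}$ is one point.

A tangent vector to ${\cal O}$ at this point has the form
$(Av_1,\dots,Av_n)$, where $A$ is skew-Hermitian with zero diagonal.
It is tangent to $Y$ only if $A_{ji}=0$ for all $j<i$, that is, only
if $A=0$. So the intersection is transverse, and the intersection of
$\alpha$ with ${\cal O}$ is $\pm[pt]$. Equivalently, the bundle
$\bigoplus_i{\rm pr}_i^*O(1)^{\oplus(i-1)}$ has Euler number $\pm1$
on ${\cal O}$.

{\bf Step 2}. The flag manifold has a Morse function all of whose
critical points have even index, namely a generic height function on
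an adjoint orbit. Since $\deg t=-2n$, the pearl complex of this
function is concentrated in even degrees, so its differential
vanishes. Hence every class has exactly one representing cycle. By
(L1) and Step 1, the cycle representing $\alpha\bullet[{\cal O}]$ is
$\pm$ the minimum point plus terms with positive powers of $t$. Both
assertions follow. \epf

\begin{theorem}\label{th:trace}
{\rm ({\bf Trace formula})} Let $H_1,\dots,H_n$ be continuous
functions on $M$.
\begin{description}
\item[(A)] There is an orthonormal basis $e_1,\dots,e_n$ with
$$\sum_{i=1}^nH_i(e_i)=\sum_{i=1}^nc_{i-1}(H_i).$$
\item[(B)] There is an orthonormal basis $e_1,\dots,e_n$ with
$$\sum_{i=1}^nH_i(e_i)=\sum_{i=1}^n\zeta(H_i).$$
\end{description}
\end{theorem}

\pf Put $H=H_1\oplus\cdots\oplus H_n$. By (S5), (\ref{e:control}) and
the two lemmas,
\begin{equation}\label{e:lower}
\sum_ic_{i-1}(H_i)\ge c(\alpha,H)\ge\min_{\cal O}H .
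\end{equation}
Apply this to the functions $-H_n,\dots,-H_1$. Since ${\cal O}$ is
invariant under permutations of the factors, we get
$\sum_ic_{n-i}(-H_i)\ge-\max_{\cal O}H$. By (S3),
$c_{n-i}(-H_i)=-c_{i-1}(H_i)$. Therefore
\begin{equation}\label{e:both}
\min_{\cal O}H\le\sum_ic_{i-1}(H_i)\le\max_{\cal O}H ,
\end{equation}
and (A) follows because ${\cal O}$ is connected. Now replace each
$H_i$ by $kH_i$ in (\ref{e:both}), divide by $k$ and use
(\ref{e:zeta}). This gives the same bounds for $\sum_i\zeta(H_i)$,
and hence (B). \epf

\section{Orthonormal bases and tight frames in heavy sets}\label{sec:3}

Orthonormal bases are obtained directly from Theorem~\ref{th:trace}.
For longer frames we use Naimark's observation that a tight frame is
the projection of an orthonormal basis of a larger space.

\subsection{Heavy sets and Lagrangian submanifolds}\label{sec:3.1}

Write points of $\CP^n$ as unit vectors $(z,w)\in\C^n\oplus\C$, and
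set
$$
C=\Bigl\{|w|^2=\frac1{n+1}\Bigr\}\subset\CP^n,\qquad
\sigma:C\to M,\quad \sigma(z,w)=\bar z/|z| .
$$
The symplectic reduction of $C$ is $(M,\lambda\omega)$ with
$\lambda=n/(n+1)$, and complex conjugation reverses $\omega$. So the
graph $\Sigma$ of $\sigma$ is a Lagrangian sphere $S^{2n-1}$ in the
monotone manifold $(\CP^n,\omega)\times(M,\lambda\omega)$. Being
simply connected, it is monotone with even minimal Maslov number.
Wehrheim--Woodward \cite[\S6.3]{WW} proved, by composing Lagrangian
correspondences, that
$$
HF(T^n\times T^{n-1},\Sigma;\Z_2)\ne0 .
$$
(They omit the conjugation and reverse the form on $M$ instead.) This
group is a unital module over $QH_*(\Sigma)$, so $QH_*(\Sigma)\ne0$
over $\Z_2$.

The next lemma is close to the results of Borman \cite{Bo} and
Kawamoto--Shelukhin \cite{KSh} on quasi-states and reduction. We
include a proof of the form that we need.

\begin{lemma}\label{lem:lift}
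If $S\subset M$ is heavy over $\Z_2$, then so is
$\sigma^{-1}(S)\subset\CP^n$.
\end{lemma}

\pf Let $H$ be continuous on $\CP^n$, and let $\zeta'$ denote the
quasi-state of $\CP^n$. Define $K(y)=\min_{\sigma^{-1}(y)}H$. This
function on $M$ is continuous because $\sigma$ is a circle bundle,
and $H\oplus(-K)\ge0$ on $\Sigma$. The spectral invariant of the unit
of $(M,\lambda\omega)$ is $F\mapsto\lambda c_0(F/\lambda)$. So
(\ref{e:unit}) and (S5) give
$$
0\le c([\CP^n],kH)+\lambda\,c_0(-kK/\lambda),\qquad k=1,2,\dots
$$
Divide by $k$ and let $k\to\infty$ through multiples of $n$. We obtain
$0\le\zeta'(H)-\zeta(K)$. Hence
$\zeta'(H)\ge\zeta(K)\ge\min_SK=\min_{\sigma^{-1}(S)}H$. \epf

\begin{theorem}\label{th:heavy}
\begin{description}
\item[(A)] If $S_1,\dots,S_n\subset M$ are heavy over $\F$, there is
an orthonormal basis with $e_i\in S_i$ for all $i$.
\item[(B)] If $N\ge n$ and $S_1,\dots,S_N\subset M$ are heavy over
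$\Z_2$, there is a tight frame with $x_i\in S_i$ for all $i$.
\end{description}
\end{theorem}

\pf (A) Let $H_i$ be the distance to $S_i$. By (\ref{e:heavy}),
$\zeta(H_i)=0$. Theorem~\ref{th:trace}(B) gives an orthonormal basis
with $\sum_iH_i(e_i)=0$, and so $e_i\in S_i$.

(B) Let $\tau$ be the identity of $\C^n$ if $N-n$ is even, and complex
conjugation if $N-n$ is odd. Applying Lemma~\ref{lem:lift} $N-n$
times, we find that the sets
$$
\widetilde S_i=\Bigl\{(z,w)\in\C^n\oplus\C^{N-n}\,\Bigm|\,
|z|^2=\frac nN,\ \ |w_l|^2=\frac1N\ \forall l,\ \
\frac{\tau z}{|z|}\in S_i\Bigr\}
$$
are heavy in $\CP^{N-1}$. By (A) there is an orthonormal basis
$(z^{(i)},w^{(i)})\in\widetilde S_i$ of $\C^N$. The sum of the
projections onto its vectors is the identity, so
$\sum_iz^{(i)}z^{(i)*}=I$. The unit vectors $x_i=\sqrt{N/n}\,\tau
z^{(i)}$ form the required frame. \epf

By a {\bf regular simplex} in $M$ we mean $n+1$ points represented by
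unit vectors with $\langle x_i,x_j\rangle=-1/n$ for $i\ne j$. Any two
regular simplices are unitarily congruent.

\begin{corollary}\label{cor:lag}
Let $L\subset M$ be a closed connected monotone Lagrangian submanifold
with $N_L\ge2$ and $QH_*(L)\ne0$ over $\Z_2$. Then $L$ contains an
orthonormal basis, a regular simplex, and a tight frame of every
length $N\ge n$.
\end{corollary}

\pf By (\ref{e:unit}), $L$ is heavy, so Theorem~\ref{th:heavy}
applies. It remains to see that a tight frame of length $n+1$ is a
regular simplex. Its Gram matrix is $\frac{n+1}n$ times a projection
of rank $n$, so it equals $\frac{n+1}n(I-yy^*)$ for a unit vector
$y\in\C^{n+1}$. The diagonal entries give $|y_i|^2=1/(n+1)$. After
changing the phases of the $x_i$ we have $y_i=1/\sqrt{n+1}$, and then
all other entries are $-1/n$. \epf

\subsection{Level sets of commuting functions}\label{sec:3.2}

Here we take $\F=\Q$ and use the following theorem of
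Mak--Sun--Varolgunes \cite{MSV}: {\it if two compact sets are the zero
sets of Poisson commuting smooth functions and their union is heavy,
then one of them is heavy.} It has the following known consequence.

\begin{lemma}\label{lem:fiber}
If $f_1,\dots,f_r\in C^\infty(M)$ Poisson commute, then some fiber of
$F=(f_1,\dots,f_r)$ is heavy.
\end{lemma}

\pf A closed subset of $\R^r$ is the zero set of a smooth nonnegative
function, and any two functions of $F$ commute. So the quoted theorem
applies to the preimages of two closed sets. Start with a closed box
containing $F(M)$. Its preimage $M$ is heavy. Bisect the box
repeatedly, cycling through the coordinate directions, and each time
keep a closed half whose preimage is heavy. We get decreasing heavy
sets $K_l$ whose intersection $K$ is a fiber. By compactness
$\min_{K_l}H\to\min_KH$ for every continuous $H$, so $K$ is heavy.
\epf

\begin{theorem}\label{th:inv}
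Let ${\cal F}\subset C^\infty(M)$ be any family of pairwise Poisson
commuting functions.
\begin{description}
\item[(A)] There is an orthonormal basis on which every $f\in{\cal F}$
is constant.
\item[(B)] For each $N\ge n$ there is a tight frame of length $N$ on
which every $f\in{\cal F}$ is constant.
\end{description}
\end{theorem}

\pf (A) For finite ${\cal F}$ combine Lemma~\ref{lem:fiber} with
Theorem~\ref{th:heavy}(A). In general the bases on which a given $f$
is constant form a closed subset of the compact space ${\cal O}$.
These subsets have the finite intersection property, so they have a
common point.

(B) Let $N>n$. Write points of $\CP^{N-1}$ as unit vectors
$(z,w)\in\C^n\oplus\C^{N-n}$ and put $\rho=|z|^2$. Choose a smooth
function $\chi$ on $[0,1]$ which vanishes near $0$ and has
$\chi(n/N)=1$. For $f\in{\cal F}$ define a smooth function on
$\CP^{N-1}$ by
$$
\tilde f(z,w)=\chi(\rho)\,f(z/|z|).
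$$
We claim that $\rho$ and all the $\tilde f$ commute. Brackets on
projective space may be computed, up to a constant factor, from
circle invariant extensions to the vector space. On
$\C^n\setminus\{0\}$ the functions $f(z/|z|)$ commute with $|z|^2$,
being circle invariant. Their mutual brackets vanish on the unit
sphere by hypothesis, and hence everywhere by homogeneity. Regarded as
functions on $\C^N$ that do not depend on $w$ they have the same
brackets. This proves the claim.

By (A) there is an orthonormal basis $(z^{(i)},w^{(i)})$ of $\C^N$ on
which $\rho$ and all $\tilde f$ are constant. Since
$\sum_iz^{(i)}z^{(i)*}=I$, the constant value of $\rho$ is $n/N$. The
vectors $\sqrt{N/n}\,z^{(i)}$ form a tight frame on which every $f$ is
constant. \epf

\begin{corollary}\label{cor:cover}
If a finite open cover of $M$ admits a subordinate partition of unity
by Poisson commuting functions, then one of its members contains an
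orthonormal basis.
\end{corollary}

\pf On the basis given by Theorem~\ref{th:inv}(A) one of these
functions is a positive constant. \epf

\subsection{Stability and optimality}\label{sec:3.3}

Entov--Polterovich--Zapolsky \cite{EPZ} proved that there is a
constant $C_n$ such that
\begin{equation}\label{e:epz}
|\zeta(H+K)-\zeta(H)-\zeta(K)|\le C_n\|\{H,K\}\|_\infty^{1/2}
\end{equation}
for all smooth $H,K$ on $M$. This makes Theorem~\ref{th:inv}(A)
quantitative. We keep $\F=\Q$.

\begin{proposition}\label{prop:stab}
{\rm ({\bf Stability})} Let $f_1,\dots,f_r:M\to[0,1]$ be smooth with
$\|\{f_p,f_q\}\|_\infty\le\varepsilon$ for all $p,q$. Then there is an
orthonormal basis with
$$
\sum_{i=1}^n\sum_{p=1}^r\bigl(f_p(e_i)-\zeta(f_p)\bigr)^2
\le 2nC_n\,r^{3/2}\sqrt\varepsilon .
$$
\end{proposition}

\pf Put $g_p=f_p-\zeta(f_p)$, so that $|g_p|\le1$. By
Lemma~\ref{lem:fiber} some level set of $g_p$ is heavy. By
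(\ref{e:heavy}) it is the zero level, and so $\zeta(g_p^2)=0$. Since
$\|\{g_1^2+\cdots+g_{p-1}^2,g_p^2\}\|_\infty\le4r\varepsilon$,
repeated use of (\ref{e:epz}) gives $\zeta(H)\le
2C_nr^{3/2}\sqrt\varepsilon$ for $H=\sum_pg_p^2$. Apply
Theorem~\ref{th:trace}(B) with all $H_i=H$. \epf

\begin{proposition}\label{prop:opt}
{\rm ({\bf Optimality})}
\begin{description}
\item[(i)] The functions $|z_1|^2$, ${\rm Re}(z_1\bar z_2)$ and ${\rm
Im}(z_1\bar z_2)$ are not all constant on any tight frame. So
commutativity cannot be dropped in Theorem~\ref{th:inv}.
\item[(ii)] Given $N\ge n+2$ distinct points of $M$, there are
Hamiltonian diffeomorphisms $\varphi$, arbitrarily close to the
identity, such that $\varphi(T^m)$ contains no unitary image of this
configuration. So the regular simplex in Corollary~\ref{cor:lag} has
the largest possible number of points.
\end{description}
\end{proposition}

\pf (i) On a tight frame the averages of $|z_1|^2$, $z_1\bar z_2$ and
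$|z_2|^2$ are $1/n$, $0$ and $1/n$. If the first two were constant,
then $z_1\ne0$ and $z_2=0$ at every point of the frame. This
contradicts the third average.

(ii) Let $Z\subset M^N$ be the $PU(n)$-orbit of the configuration. It
is a compact manifold with $\dim Z\le n^2-1<N(n-1)$. At distinct
points the values of a Hamiltonian vector field can be prescribed
independently. So by compactness there are smooth functions
$h_1,\dots,h_r$ on $M$ whose vector fields, acting diagonally, span
$T_xM^N$ for each $x\in Z$. Let $\varphi_s$ be the time-one map of
$\sum_ps_ph_p$. For $s$ in a small ball $D\subset\R^r$ about $0$ the
map
$$
D\times Z\to M^N,\qquad
(s,x)\mapsto(\varphi_s^{-1}x_1,\dots,\varphi_s^{-1}x_N)
$$
is a submersion. The preimage of $(T^m)^N$ is a manifold of dimension
$r+\dim Z-N(n-1)<r$, so its projection to $D$ has measure zero. Any
$s$ outside this projection will do. \epf

\section{Orthogonal points in symplectic balls}\label{sec:4}

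A {\bf ball of capacity $a$} in $M$ is the image of
$\{z\in\C^m\,|\,\pi|z|^2\le a\}$ under a symplectic embedding.
Comparing volumes gives $a<1$. We do not assume that the embedding is
isotopic to a standard one. The {\bf Gromov width} $w(U)$ of an open
set $U$ is the supremum of the capacities of the balls in $U$. Balls
need not be heavy, so we shall use part (A) of Theorem~\ref{th:trace}.

\subsection{Spectral invariants of radial functions}\label{sec:4.1}

Fix a ball $B\subset M$ of capacity $a$, with radial coordinate
$r=\pi|z|^2$, and put
$$
b=1-a,\qquad\delta=1-nb .
$$
For $s>0$ and $0<h\le sa$ let
$$
H_{s,h}=\min\{h,\,s(a-r)\}\ \mbox{ on }B,\qquad
H_{s,h}=0\ \mbox{ outside }B .
$$
Write $G=H_{1,a}$, so that $H_{s,sa}=sG$. We shall follow the spectral
invariants of these functions through their action spectra, a method
used for example in \cite{Se}. The first lemma is proved in
Appendix~\ref{app:A}.

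\begin{lemma}\label{lem:spec}
For $0\le j\le m$ the number $c_j(H_{s,h})$ is $0$ or one of
\begin{eqnarray}
&&a-jb+q\delta,\hspace{37mm} j+1+nq\le s,\label{e:type1}\\
&&h\Bigl(1-\frac{j+nq}s\Bigr)-jb+q\delta,\qquad\quad j+nq\le s,
\label{e:type2}
\end{eqnarray}
where $q$ is a nonnegative integer.
\end{lemma}

\begin{lemma}\label{lem:cone}
$c_{p-1}(pG)\ge1-pb$ for every integer $p\ge1$.
\end{lemma}

\pf For $0<s<1$ Lemma~\ref{lem:spec} shows that $c_0(sG)$ is $0$ or
$sa$. It is positive by (S1) and (S4), because $sG$ lies above a
nonzero $C^2$-small function $\ge0$. Letting $s\to1$ we get
$c_0(G)=a$, and so $c_m(-G)=-a$ by (S3). Now (S2) gives
$c_{mp}(-pG)\le-pa$, and (S3) turns this into $c_{m-mp}(pG)\ge pa$.
Since $m-mp=(p-1)-n(p-1)$, (S1) yields
$c_{p-1}(pG)\ge pa-(p-1)=1-pb$. \epf

\begin{lemma}\label{lem:flat}
Let $0\le j\le m$, $0<h\le a$ and $\varepsilon>0$. There is a
continuous function $F:M\to[0,h]$ which vanishes outside $B$ and
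satisfies
$$c_j(F)\ge h-jb-\varepsilon .$$
\end{lemma}

\pf For $s\ge j+1$ put
$$
h(s)=\frac{as}{s-j}\le sa,\qquad\gamma(s)=c_j(H_{s,h(s)}).
$$
The function $\gamma$ is continuous, and $\gamma(j+1)\ge a-jb$ by
Lemma~\ref{lem:cone}. Along this path the values $0$ and
(\ref{e:type1}) are constant, while (\ref{e:type2}) equals
$$
a\Bigl(1-\frac{nq}{s-j}\Bigr)-jb+q\delta ,
$$
which is nondecreasing in $s$. So on any compact interval the graph of
$\gamma$ lies in the union of finitely many graphs of nondecreasing
analytic functions. Distinct graphs of this kind meet in finitely many
points, and between these points $\gamma$ follows a single graph.
Hence $\gamma$ is nondecreasing, and $\gamma(s)\ge a-jb$ for all $s$.

Choose $s$ so large that $h(s)\le a+\varepsilon$, and set
$F=\min\{H_{s,h(s)},h\}$. Then $F\ge H_{s,h(s)}-(a+\varepsilon-h)$,
and the estimate follows from (S1). \epf

A standard ball of capacity greater than $1-1/n$ contains $T^m$ and is
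therefore heavy. The same conclusion holds for every embedding.

\begin{proposition}\label{prop:ball}
If $a>1-1/n$, then $B$ is heavy over $\Z_2$ and over $\Q$.
\end{proposition}

\pf Now $\delta>0$. The limit $E(h)=\lim_{s\to\infty}c_0(H_{s,h})$
exists by monotonicity. It is $1$-Lipschitz in $h$ and satisfies
$E(h)\le h$. Take $j=0$ and $s>nh/\delta$ in Lemma~\ref{lem:spec}. The
value (\ref{e:type2}) is $h+q(\delta-nh/s)$, which exceeds $h$ unless
$q=0$. So either $E(h)=h$, or $E(h)$ lies in the closed discrete set
$\{0\}\cup\{a+q\delta\,|\,q\ge0\}$.

Suppose $E(h_0)<h_0$ for some $h_0$. By the Lipschitz property
$E(h)<h$ for all $h\ge h_0$, so $E$ is constant on $[h_0,\infty)$. But
for $p=nk+1$, (S1) and Lemma~\ref{lem:cone} give
$$
E(pa)\ge c_0(pG)=c_{nk}(pG)+k\ge a+k\delta ,
$$
which is unbounded in $k$. Hence $E(h)=h$ for all $h>0$.

Let $K$ be continuous. After adding a constant we may assume $K>0$.
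Put $\mu=\min_BK$. Then $kK\ge H_{s,k\mu}$ for all large $s$, so
$c_0(kK)\ge E(k\mu)=k\mu$. Thus $\zeta(K)\ge\mu$. \epf

\subsection{Gromov widths of sets without orthogonal points}\label{sec:4.2}

\begin{theorem}\label{th:balls}
\begin{description}
\item[(A)] Let $2\le k\le n$, and let $B_1,\dots,B_k\subset M$ be
balls of capacities $a_1\le\cdots\le a_k$ with
\begin{equation}\label{e:cond}
a_1>\sum_{i=2}^k(i-1)(1-a_i).
\end{equation}
Then there are mutually orthogonal points $e_i\in B_i$, $1\le i\le k$.
\item[(B)] Let $N\ge n$, and let $B_1,\dots,B_N\subset M$ be balls of
capacities greater than $1-1/n$. Then there is a tight frame with
$x_i\in B_i$ for all $i$.
\end{description}
\end{theorem}

\pf (A) Put $h=a_1$. For $i\le k$ Lemma~\ref{lem:flat} gives
$F_i:M\to[0,h]$, vanishing outside $B_i$, with
$$
c_{i-1}(F_i)\ge h-(i-1)(1-a_i)-\varepsilon .
$$
Put $F_i=0$ for $k<i\le n$. By Theorem~\ref{th:trace}(A) there is an
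orthonormal basis with
$$
\sum_{i=1}^kF_i(e_i)\ge kh-\sum_{i=2}^k(i-1)(1-a_i)-k\varepsilon .
$$
For small $\varepsilon$ the right side exceeds $(k-1)h$, by
(\ref{e:cond}). Each term on the left is at most $h$, so all of them
are positive. Hence $e_i\in B_i$.

(B) follows from Proposition~\ref{prop:ball} and
Theorem~\ref{th:heavy}(B). \epf

For $2\le k\le n$ let $w_k(n)$ be the supremum of the Gromov widths of
the open subsets of $\CP^{n-1}$ which contain no $k$ mutually
orthogonal points.

\begin{corollary}\label{cor:width}
\begin{description}
\item[(i)] If $U,V\subset M$ are open and no point of $U$ is
orthogonal to a point of $V$, then
$$w(U)+w(V)\le1 .$$
Equality occurs for every value of $w(U)$ in $(0,1)$.
\item[(ii)] $w_2(n)=1/2$ and $w_n(n)=1-1/n$, and both suprema are
attained.
\item[(iii)] For all $2\le k\le n$,
$$1-\frac1k\le w_k(n)\le1-\frac1{1+\binom k2}.$$
\end{description}
\end{corollary}

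\pf The inequality in (i) is Theorem~\ref{th:balls}(A) with $k=2$. The
upper bound in (iii) is Theorem~\ref{th:balls}(A) with
$B_1=\cdots=B_k$, and for $k=2$ it equals $1/2$. The upper bound for
$w_n(n)$ is Theorem~\ref{th:balls}(B) with $N=n$.

For the converse statements consider the cap $U_\beta=\{|z_1|^2>
\beta\}$, $0<\beta<1$. It is symplectomorphic to the open ball of
capacity $1-\beta$. By Bessel's inequality the values of $|z_1|^2$ at
mutually orthogonal points have sum at most $1$. So no point of
$U_\beta$ is orthogonal to a point of $U_{1-\beta}$, and $U_{1/k}$
contains no $k$ mutually orthogonal points. \epf

\begin{remark}\label{rem:barrier}
{\rm Part (i) resembles Gromov's theorem \cite{Gr} that two disjoint
balls in $M$ have total capacity at most $1$, with non-orthogonality
in place of disjointness. It can also be read as follows: the union of
the hyperplanes $x^\perp$, where $x$ runs over any ball of capacity
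$a$, meets every ball of capacity greater than $1-a$.

\noindent{\bf Question}.\quad Is $w_k(n)=1-1/k$ also for $2<k<n$? The
first case not decided here is $2/3\le w_3(4)\le3/4$.}
\end{remark}

\appendix
\section{Appendix:\quad Periodic orbits of radial Hamiltonians}\label{app:A}

We recall the standard description of these orbits and deduce
Lemma~\ref{lem:spec}. The action of a $1$-periodic orbit $x$ with
capping disc $v$ is $\int_0^1H(t,x(t))\,dt-\int v^*\omega$. The
Conley--Zehnder index is normalized to be the Morse index for a
$C^2$-small Morse function. Attaching $d$ lines to the capping,
$d\in\Z$, lowers the action by $d$ and the index by $2nd$. The
invariants $c_j$ are $1$-Lipschitz for time-dependent Hamiltonians as
well. For a nondegenerate Hamiltonian, $c_j$ is the action of a capped
orbit of index $2m-2j$ \cite{Oh,EP1}.

Let $B$ be a ball of capacity $a$. Let $f$ be a smooth function on
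$[0,a]$ with $f'<0$ on some interval $[0,a')$, $a'<a$, and $f=0$ on
$[a',a]$. Assume that $f'(0)>-1$, and that $f''\ne0$ wherever $f'$ is
a negative integer. Let $H=f(r)$ on $B$ and $H=0$ elsewhere. Then
there are arbitrarily small nondegenerate perturbations of $H$ whose
orbits are as follows (see \cite{Oa,Se}). Nonconstant orbits are
capped inside $B$, and the actions are given up to an arbitrarily
small error.

\begin{description}
\item[(a)] Constant orbits near the set $\{H=0\}$. They have action
$0$ and index in $[0,2m]$.
\item[(b)] The center of $B$. It has action $f(0)$ and index $2m$.
\item[(c)] Two orbits for each sphere on which $f'(r)=-l$, where $l$
is a positive integer. Both have action $f(r)+lr$. Their indices are
$2ml+1$ and $2m(l+1)$ if $f''(r)<0$, and they are $2ml$ and
$2m(l+1)-1$ if $f''(r)>0$.
\end{description}

\noindent{\bf Proof of Lemma~\ref{lem:spec}.}\quad First assume that
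$s\notin\Z$ and $h<sa$, and put $r_0=a-h/s>0$. Approximate
$\min\{h,s(a-r)\}$ uniformly by functions $f$ as above, chosen as
follows. The derivative $f'$ is a small negative constant up to a
short interval about $r_0$, on which it decreases to $-s$. It stays
equal to $-s$ up to a short interval near $a$, on which it increases
to $0$. We list the limiting actions of the capped orbits of the even
index $2m-2j$, writing $d$ for the number of attached lines.

In case (a) the index in $[0,2m]$ and the number $2m-2j\in[0,2m]$
differ by $2nd$. So $d=0$ and the action is $0$.

For a sphere near $r=a$ we have $f''>0$. Only the index $2ml$ is even,
and we need $2ml-2nd=2m-2j$ with $1\le l\le s$. Since $m\equiv-1$
modulo $n$ and $0\le j\le m$, the solutions are $l=j+1+nq$, $d=j+mq$
with $q\ge0$. The limiting action is $la-d=a-jb+q\delta$, which is
(\ref{e:type1}).

For a sphere near $r=r_0$ we have $f''<0$, and the even index is
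$2m(l+1)$. The center may be included here as the case $l=0$. We need
$2m(l+1)-2nd=2m-2j$ with $0\le l\le s$. The solutions are $l=j+nq$,
$d=j+mq$ with $q\ge0$. The limiting action is
$$
h+lr_0-d=h\Bigl(1-\frac ls\Bigr)-jb+q\delta ,
$$
which is (\ref{e:type2}).

The list is finite, so by continuity $c_j(H_{s,h})$ belongs to it. If
$s\in\Z$ or $h=sa$, apply this to $H_{s',h}$ with $s'\notin\Z$,
$s'>s$, and let $s'$ decrease to $s$. \epf

\end{document}
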